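# Sharp quermassintegral inequalities for k-convex domains without star-shapedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp inequality between the volume and the total $k$-th mean curvature for every $k$-convex domain in $\mathbb R^{n+1}$. It follows from Alexandrov–Fenchel inequalities for the outer quermassintegrals of an arbitrary domain. The same construction gives all the quermassintegral inequalities for sublevel sets of Hessian-admissible functions. By a separate transport argument we prove the sharp inequality between the area and the total $k$-th mean curvature of every $(k+1)$-convex domain. In particular, Minkowski's inequality holds in all dimensions for closed embedded hypersurfaces of positive scalar curvature.

## 1. Introduction

Throughout, $n\ge2$ and $1\le k\le n-1$. A *domain* is a nonempty bounded open set $\Omega\subset\mathbb R^{n+1}$ with smooth boundary $\Sigma$. It need not be connected. Let $\nu$ be the outer normal, $A=d\nu$, and $H_j=\sigma_j(A)/\binom nj$. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ be the Gårding cone. The domain is *$k$-convex* if $A\in\overline\Gamma_k$ on $\Sigma$; every domain is $0$-convex. Define the radii

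$$\rho_{-1}(\Omega)=\Big(\frac{|\Omega|}{|B_1|}\Big)^{\frac1{n+1}},\qquad \rho_j(\Omega)=\Big(\frac1{|\mathbb S^n|}\int_\Sigma H_j\Big)^{\frac1{n-j}} .$$

For convex domains the Alexandrov–Fenchel inequalities give

$$\rho_{-1}\le\rho_0\le\rho_1\le\dots\le\rho_k. \tag{1.1}$$

Whether (1.1) holds for all $k$-convex domains is a long-standing problem. It is the open problem that motivates the quermassintegral inequality of Pham [P].

### Previous results

- Trudinger [T] stated (1.1) for $k$-convex domains in 1994, but his argument is incomplete; see [GL].
- Guan and Li [GL] proved (1.1) for star-shaped $k$-convex domains. There are recent versions for spiral-star-shaped domains [S] and axisymmetric domains [SW].
- Under the stronger assumption of $(k+1)$-convexity, Chang and Wang [CW1] proved (1.1) with non-sharp constants. Under that assumption the sharp inequality $\rho_{-1}\le\rho_k$ is due to Chang and Wang [CW2] for $k\le2$ and to Qiu [Q] in general.
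- For $k=1$, Huisken proved $\rho_0\le\rho_1$ for outward-minimizing domains, using the weak inverse mean curvature flow [HI]. Agostiniani, Fogagnolo and Mazzieri [AFM] gave another proof, and obtained $\rho_{-1}\le\rho_1$ for all mean-convex domains.
- For $n=2$, the inequality $\rho_0\le\rho_1$ has very recently been proved for all mean-convex domains [LL, M1, M2].

To my knowledge, for $k\ge2$ no inequality in (1.1) involving $\rho_k$ was known for general $k$-convex domains.

### New results

Let $H_k^+=H_k$ where $A\in\Gamma_k$, and $H_k^+=0$ elsewhere. This is a continuous function of $A$. Define $\rho_k^+$ like $\rho_k$, with $H_k^+$ in place of $H_k$. Define the *outer radii*

$$\rho_j^*(\Omega)=\inf\{\rho_j(D): D\supset\Omega \text{ is a $j$-convex domain}\}.$$

**Theorem 1.** *Every domain satisfies*
$$\rho_{-1}\le\rho_0^*\le\rho_1^*\le\dots\le\rho_{k-1}^*\le\rho_k^+ ,$$
*and $\rho_{-1}=\rho_k^+$ only for balls. In particular, every $k$-convex domain satisfies*
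$$\int_\Sigma H_k\ \ge\ |\mathbb S^n|\Big(\frac{|\Omega|}{|B_1|}\Big)^{\frac{n-k}{n+1}},$$
*with equality only for balls.*

Theorem 1 also gives $\rho_{k-1}\le\rho_k$ for every $k$-convex domain that is outward minimizing in the sense that $\rho^*_{k-1}=\rho_{k-1}$. This extends Huisken's theorem to all $k$.

**Theorem 2.** *The whole chain (1.1) holds in each of the following cases.*

*(a) $\overline\Omega=\{\phi\le0\}$, where $\phi$ is smooth on a convex open set $U\supset\overline\Omega$, $D^2\phi\in\overline\Gamma_{k+1}$, and $0$ is a regular value.*

*(b) $\Omega$ is $k$-convex and fills at least the fraction $1/e$ of the volume of some ball containing it.*

The sets in (a) are those to which (1.1) is applied in the symmetrization of Hessian equations on convex domains, where one has had to assume convex level sets (see [DG]). They include the strictly $k$-convex star-shaped domains, as one sees from a high power of the gauge function. They can also have the homotopy type of any domain in $\mathbb R^{n-k}$: take $\phi=f(y')+N|y''|^2$ with $y''\in\mathbb R^{k+1}$ and $N$ large.

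**Theorem 3.** *Every $(k+1)$-convex domain satisfies $\rho_0\le\rho_k$, with equality only for balls. In particular, every closed connected embedded hypersurface of positive scalar curvature satisfies*
$$\int_\Sigma H_1\ge|\mathbb S^n|^{1/n}\,|\Sigma|^{(n-1)/n}.$$

We do not prove the full conjecture. For $n\ge3$, the inequality $\rho_{k-1}\le\rho_k$ for arbitrary $k$-convex domains remains open, even for $k=1$.

### Method

The inverse curvature flow used in [GL] can become singular without star-shapedness. However, a thin cone over any domain is star-shaped in $\mathbb R^{n+2}$. We use such a cone as the obstacle in an elliptic problem that has a $C^{1,1}$ solution. The horizontal slices of the solution behave, on average, like a weak inverse curvature flow. This is a fully nonlinear relative of the elliptic regularization in [HI].

For Theorem 3 we transport the area measure to the sphere. Transport was used for related inequalities in [CW1, CW2, Q, BE]. Here we combine it with an exact integral identity and an estimate along each transport ray.

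## 2. Algebraic preliminaries

For a symmetric $N\times N$ matrix $A$, the Newton tensors are $T_0=\mathrm{Id}$ and $T_j=\sigma_j\mathrm{Id}-AT_{j-1}$. They satisfy

$$\operatorname{tr}T_j=(N-j)\sigma_j,\qquad \operatorname{tr}(AT_j)=(j+1)\sigma_{j+1},\qquad T_j(e,e)=\sigma_j(A|_{e^\perp})$$

for unit vectors $e$. On a Euclidean hypersurface they are divergence-free [R]. If $Q$ fixes $e^\perp$ and multiplies $e$ by $t$, then

$$\sigma_j(QAQ)=t^2\sigma_j(A)+(1-t^2)\sigma_j(A|_{e^\perp}). \tag{2.1}$$

We use the following standard facts [G, HS].

- $\Gamma_j$ is a convex cone, stable under adding nonnegative matrices. The polarization of $\sigma_j$ is nonnegative on $\overline\Gamma_j\times\dots\times\overline\Gamma_j$.
- If $A\in\Gamma_j$, then $T_{j-1}>0$ and $A|_{e^\perp}\in\Gamma_{j-1}$.
- The function $F=\sigma_k/\sigma_{k-1}$ is elliptic and concave on $\Gamma_k$. Moreover $F\le\sigma_1$ and $F\le C\sigma_k^{1/k}$. Hence $\{A\in\Gamma_k:|A|\le C,\ F\ge 1/C\}$ is compact and convex.

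We will work with hypersurfaces of dimension $n+1$ but need Newton's inequality with the constant of dimension $n$, namely
$$N_k=\frac{k(n-k)}{(k+1)(n-k+1)}.$$

**Lemma 2.1.** *Let $b=1-2N_k+N_kN_{k-1}$. For every $(n+1)\times(n+1)$ matrix $A\in\Gamma_k$ and every vector $v$ with $|v|\le1$,*
$$\sigma_{k+1}\le F\,\big[N_k\sigma_k+b\,T_{k-1}(Av,v)+(1-|v|^2)\sigma_k\big].$$

*Proof.* Let $x$ be an eigenvalue of $A$, and let $s_j$ be the elementary symmetric functions of the other $n$ eigenvalues, with $s_{-1}=0$. Since $\sigma_j=s_j+xs_{j-1}$,

$$\sigma_k(N_k\sigma_k+bxs_{k-1})-\sigma_{k+1}\sigma_{k-1}=q_0+q_1x+q_2x^2+(1-N_k)(1-N_{k-1})s_{k-1}^2x^2,$$

where
$$q_0=N_ks_k^2-s_{k+1}s_{k-1},\quad q_1=N_kN_{k-1}s_ks_{k-1}-s_{k+1}s_{k-2},\quad q_2=N_{k-1}s_{k-1}^2-s_ks_{k-2}.$$

Newton's inequalities give $q_0,q_2\ge0$. If $k=1$ then $q_1=0$. If $k\ge2$, put $p_j=s_j/\binom nj$. The cubic $p_{k-2}t^3+3p_{k-1}t^2+3p_kt+p_{k+1}$ has only real roots by Rolle's theorem. As in [Ro], its discriminant is therefore nonnegative:
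$$(p_kp_{k-1}-p_{k+1}p_{k-2})^2\le4(p_k^2-p_{k+1}p_{k-1})(p_{k-1}^2-p_kp_{k-2}).$$
This says that $q_1^2\le4N_kN_{k-1}q_0q_2\le4q_0q_2$.

Hence $\sigma_{k+1}\le F(N_k\sigma_k+bxs_{k-1})$. Sum over the eigenvalues with weights $v_i^2$, and add $1-|v|^2$ times Newton's inequality $\sigma_{k+1}\le F\sigma_k$. ∎

## 3. An obstacle problem for star-shaped hypersurfaces

Put $m=n+1$. A function $u$ on $\mathbb S^m$ defines a hypersurface $M=\{e^{u(\theta)}\theta\}\subset\mathbb R^{m+1}$. Write $X$ for the position vector and $h=X\cdot\nu=|X|/\sqrt{1+|\nabla u|^2}$. Let
$$c_*=\frac{n-k+1}{k}=F(1,\dots,1,0),$$
so that $F(\mathrm{Id})=c_*+1/k$.

**Lemma 3.1.** *Let $g\in C^\infty(\mathbb S^m)$, and let $c:(0,\infty)\to(0,c_*]$ be smooth and nonincreasing. There is $u\in C^{1,1}(\mathbb S^m)$ with $u\ge g$ and the following properties.*

1. *Almost everywhere on $M$, $A$ lies in a compact convex subset of $\Gamma_k$ and $hF\ge c(|X|)$. On $\{u>g\}$, $M$ is smooth and $hF=c(|X|)$.*
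2. *$\operatorname{Lip}u\le\operatorname{Lip}g$.*
3. *If $\iota$ is a reflection and $g\le g\circ\iota$ on a hemisphere bounded by its mirror, then $u\le u\circ\iota$ on that hemisphere.*

*Proof.* For $0<\delta<1$ consider the equation
$$hF=c(|X|)+e^{(g-u)/\delta},\qquad A\in\Gamma_k. \tag{3.1}$$
We derive estimates independent of $\delta$.

*Lower order estimates.* The eigenvalues of $hA$ depend only on $\nabla u$ and $\nabla^2u$, and they decrease when $\nabla^2u$ increases. Suppose $u_1,u_2$ solve (3.1) with data $g_1,g_2$. At a positive local maximum of $u_1-u_2$ the equation then gives $u_1-u_2\le g_1-g_2$. Comparing $u$ with its rotations and reflections proves properties 2 and 3 for solutions of (3.1).

At a maximum of $u$ we have $hF\ge c_*+1/k$, so $u\le\max g+\delta\log k$. At a maximum of $g-u$ we have $hF\le h\sigma_1\le C(g)$, so $g-u\le C\delta$. Thus $|X|$, $h$ and $F$ are bounded above and below by positive constants.

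*Curvature estimate.* Let $K=\kappa_1/h$ be the maximum of $A(e,e)/h$ over the unit tangent bundle. Diagonalize $A$ at the maximum point, with $e=e_1$. There $\nabla A_{11}=K\nabla h$. We use the identities
$$\nabla_{ii}A_{11}=\nabla_{11}A_{ii}+\kappa_i\kappa_1^2-\kappa_i^2\kappa_1,\qquad \nabla_{ii}h=\nabla_{X^T}A_{ii}+\kappa_i-h\kappa_i^2 .$$
By the concavity and homogeneity of $F$,
$$0\ge F^{ii}\nabla_{ii}(A_{11}-Kh)\ge\nabla_{11}F+F\kappa_1^2-K(\nabla_{X^T}F+F).$$

Let $\Psi=\log(hF)$. We have $\nabla_{11}F/F\ge\nabla_{11}\Psi-\nabla_{11}h/h$ and $\nabla_{11}h/h=K\nabla_{X^T}\log h+K-\kappa_1^2$. Therefore
$$0\ge 2\kappa_1^2-2K+\nabla_{11}\Psi-K\nabla_{X^T}\Psi .$$

By (3.1), $\Psi$ is the restriction of the ambient function $\beta(\varphi_1,\varphi_2)$, where
$$\varphi_1=\log c(|X|),\qquad \varphi_2=g(X/|X|)-\log|X|,\qquad \beta=\log(e^{\varphi_1}+e^{\varphi_2/\delta}).$$
In terms of ambient derivatives, $\nabla_{11}\Psi-K\nabla_{X^T}\Psi=D^2\Psi(e_1,e_1)-K\,X\cdot D\Psi$. The function $\beta$ is convex, with partial derivatives $0<\beta_1<1$ and $\beta_2>0$. Also $X\cdot D\varphi_1\le0$ and $X\cdot D\varphi_2=-1$. Hence
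$$0\ge2h^2K^2-2K-C+\beta_2(K-C).$$
This bounds $K$. Since $\sigma_1>0$, it bounds $|A|$, so $A$ stays in a compact convex subset of $\Gamma_k$.

*Existence.* Equation (3.1) is now uniformly elliptic and concave, so the Evans–Krylov and Schauder estimates apply. Its linearization is invertible, because the right side is strictly decreasing in $u$. For $g=0$ there is a constant solution. The continuity method along $sg$, $0\le s\le1$, gives a smooth solution $u_\delta$.

Let $\delta\to0$ along a subsequence. Then $u_\delta$ converges in $C^1$, and weakly-∗ in $W^{2,\infty}$, to some $u\ge g$. The almost everywhere statements in property 1 pass to the limit by convexity. On $\{u>g\}$ the penalty, as a function of $X$, tends to zero locally with all derivatives. So the convergence there is smooth. ∎

Mollifying $u$ and adding small constants gives smooth hypersurfaces with $A\in\Gamma_k$ that enclose $M$ and converge to it in every $W^{2,p}$, $p<\infty$. This justifies the integrations by parts below.

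## 4. Proofs of Theorems 1 and 2

Put $d=n-k+1$. A *defining function* for $\Omega$ is a function $\phi\in C^\infty(\mathbb R^m)$ such that $\overline\Omega=\{\phi\le0\}$, zero is a regular value, and $\phi=\alpha\sqrt{1+|y|^2}-\alpha'$ outside a ball, with $\alpha>0$.

**Proposition 4.1.** *Assume that $\rho^*_{k-1}(B_r)\ge r$ for all $r$. Let $\Omega\subset B_R(0)$ be a domain with defining function $\phi$. Then there are numbers $r_1,r_2$ with*
$$\rho^*_{k-1}(\Omega)\le r_1\le r_2\le\rho_k^+(\Omega), \tag{4.1}$$
$$R\,r_2^{d-1}-r_1^d\le\frac1{|\mathbb S^n|}\int_\Sigma(R-y\cdot\nu)H_k^+ . \tag{4.2}$$
*If $D^2\phi\in\Gamma_{k+1}$ everywhere, then $r_1=\rho_{k-1}(\Omega)$.*

The proof occupies §§4.1–4.4.

### 4.1. A thin obstacle

We use a small parameter $\eta$ and a large parameter $L$. Write
$$X=(x,z)\in\mathbb R^m\times\mathbb R,\qquad \zeta=z/L,\qquad y=x/\zeta .$$
The letter $J$ denotes a compact interval in $(0,\infty)$. Test functions belong to $C_c^\infty(0,\infty)$ and are evaluated at $\zeta$. Constants in $O(\cdot)$ may depend on $\eta$, on $J$ and on the $C^2$ norms of the test functions, but not on $L$. We always take $L$ large in terms of $\eta$ and $J$.

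In the cone $|x|\le z$, define the obstacle by
$$\mathcal O=\{\zeta\le e^{-\phi(y)/\eta}\}.$$
Its radial function is $e^g$, with $g=\log L-\phi(y)/\eta+\frac12\log(1+|y|^2/L^2)$. There is $R_0=R_0(\phi)$ such that $g$ is radially decreasing on $R_0\le|y|\le L$, and its values on $|y|\le R_0$ are at least its value on $|y|=R_0$. Extend $g$ to the rest of $\mathbb S^m$ as a smooth nonincreasing function of the distance from the north pole, with $\operatorname{Lip}g\le CL/\eta$.

Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(0,\frac18]$ and $\vartheta=0$ on $[\frac14,\infty)$. Apply Lemma 3.1 with
$$c(r)=c_*\big(L^{-1}+(1-L^{-1})\vartheta(r/L)\big).$$
Let $E$ be the body bounded by $M$, and let $E_\zeta\subset\mathbb R^m$ be its slice at height $\zeta L$. We call $M\cap\mathcal O$ the *contact set*. We need four properties.

**(P1)** *$|x|=O(1)$ on $E$.*

The obstacle lies in a centred ellipsoid of revolution with horizontal semi-axis $a=O(1)$ and vertical semi-axis $aL$. On its boundary $h\ge a$, $n$ principal curvatures equal $h/a^2$, and the last is positive. So $hF>c_*$ there. If $E$ were not contained in the ellipsoid, a larger dilate of the ellipsoid would touch $M$ from outside, away from the contact set. This contradicts $hF\le c_*$ at that point of $M$.

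**(P2)** *$h\ge\eta\zeta/C$ on $M$.*

This follows from property 2 of Lemma 3.1.

**(P3)** *If $\zeta\in J$ and $x\in E_\zeta$, then $E_\zeta$ contains the centred ball of radius $|x|-5R_0\zeta$.*

We use Alexandrov reflection, as in [CG]. Let $|x'|\le|x|-5R_0\zeta$. The directions $\theta,\theta'$ of $(x,z),(x',z)$ have distances from the pole that differ by more than $2R_0/L$. So the cap $\{|y|\le R_0\}$ lies on the side of $\theta'$ of the mirror exchanging $\theta$ and $\theta'$. Property 3 of Lemma 3.1 gives $u(\theta)\le u(\theta')$. Hence $x'\in E_\zeta$.

For the fourth property, consider a level set of $z\,w(y)$, where $w>0$ is smooth and $y$ stays bounded. Put $p=L\,Dw/w$ and $Q=(\mathrm{Id}+p\otimes p)^{-1/2}$. The tangent vectors are $(v+v_zy/L,\,v_z)$ with $v_z=-p\cdot v$. On such a vector the Hessian of $zw$ equals $L^2z^{-1}D^2w(v,v)$. The gradient of $zw$ has length $w\sqrt{1+|p|^2}\,(1+O(1/L))$. Thus, in a suitable orthonormal basis,

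$$h=\frac{z\,(1+O(1/L))}{\sqrt{1+|p|^2}},\qquad hA=\frac{L^2}{1+|p|^2}\Big(Q\frac{D^2w}{w}Q+O(1/L)\Big). \tag{4.3}$$

Taking $w=e^{\phi/\eta}$ gives the following.

**(P4)** *Let $\eta$ be small in terms of $J$. As $L\to\infty$, uniformly on $\partial\mathcal O\cap\{\zeta\in J\}$,*
$$h\to\frac{\eta\zeta}{|D\phi|},\qquad \nu\to(\nu_\phi,0),\qquad A\to\zeta^{-1}A_\phi\oplus0,\qquad L^{-1}d\mathcal H^m\to\zeta^n\,d\mathcal H^n(y)\,d\zeta .$$

Here $y$ ranges over $\{\phi=-\eta\log\zeta\}$, which has normal $\nu_\phi$ and shape operator $A_\phi$. These hypersurfaces converge smoothly to $\Sigma$ as $\eta\to0$. Almost everywhere on the contact set, $M$ and $\partial\mathcal O$ have the same normal and shape operator.

### 4.2. Integral identities

Unmarked integrals are over $M$. Let $\nu_z$ be the vertical component of $\nu$.

**Lemma 4.2.** *For $0\le j\le k$ and every test function $\chi$,*
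$$\int_{\zeta\in J}(1+h)\sigma_j=O(L),\qquad\int_{\zeta\in J}|\nu_z|\sigma_j=O(1), \tag{4.4}$$
$$\int\chi\,c(|X|)\,T_{k-1}(A\nabla z,\nabla z)=O(1), \tag{4.5}$$
$$\int\big(\zeta\chi'+(m-j)\chi\big)\sigma_j=(j+1)\int\chi h\sigma_{j+1}+O(1), \tag{4.6}$$
$$d\int\chi\sigma_{k-1}=k\int\chi\,(x\cdot\nu)\sigma_k+O(1). \tag{4.7}$$

*Proof.* We have $\nabla\nu_z=A\nabla z$ and
$$\operatorname{div}(T_jX^T)=(m-j)\sigma_j-(j+1)h\sigma_{j+1},\qquad\operatorname{div}(T_j\nabla z)=-(j+1)\nu_z\sigma_{j+1}.$$
The first divergence formula gives
$$(j+1)\int\chi h\sigma_{j+1}=(m-j)\int\chi\sigma_j+\int\chi'\,T_j(X^T/L,\nabla z). \tag{4.8}$$

By (P1), the part $\{\zeta\in J\}$ of $M$ lies over a spherical cap of radius $O(1/L)$. Since $h\,d\mathcal H^m=|X|^{m+1}d\theta$, we get $\int_{\zeta\in J}h=O(L)$. For $j<k$ we have $0\le T_j\le m\sigma_j$. So (4.8), (P2) and induction on $j$ give the first estimate in (4.4). The second follows from $z\nu_z=h-x\cdot\nu$.

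Let $V$ be $\nabla z$ or $X^T/L$, and let $f$ be $\chi$ or $\chi\,c(|X|)$, so that $|\nabla f|=O(1/L)$. For $1\le j\le k$, (4.4) gives
$$\int f\,T_{j-1}(V,A\nabla z)=-\int\nu_z\operatorname{div}(fT_{j-1}V)=O(1).$$
This proves (4.5).

Now use $T_j=\sigma_j\mathrm{Id}-AT_{j-1}$, $|\nabla z|^2=1-\nu_z^2$ and $X^T\cdot\nabla z=z-h\nu_z$. For $0\le j\le k$ we obtain
$$\int\chi T_j(\nabla z,\nabla z)=\int\chi\sigma_j+O(1),\qquad\int\chi T_j(X^T/L,\nabla z)=\int\chi\zeta\sigma_j+O(1).$$
The second relation, applied to $\chi'$, turns (4.8) into (4.6). The first gives (4.7), because $x^T=X^T-z\nabla z$ is $O(1)$ and
$$\operatorname{div}(T_{k-1}x^T)=(d+1)\sigma_{k-1}-T_{k-1}(\nabla z,\nabla z)-k(x\cdot\nu)\sigma_k.\qquad∎$$

### 4.3. Comparison with slices

Define $\lambda(\zeta)$ by $\zeta\lambda'=(1-\vartheta)\lambda$ and $\lambda(1)=1$. Then $\lambda=\zeta$ for $\zeta\ge\frac14$, and $\lambda$ is a constant $\lambda_0>0$ for $\zeta\le\frac18$.

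A *weight* is a test function $\psi\ge0$ with $\int_0^\infty\psi\,d\zeta=1$. Put
$$\mathcal I_j(\psi)=\frac1{L\binom nj|\mathbb S^n|}\int\psi\,\lambda^{j-n}\sigma_j .$$

**Lemma 4.3.** *Let $D$ be a domain with $\lambda(\zeta)D\subset E_\zeta$ for all $\zeta\in\operatorname{supp}\psi$. Then $\mathcal I_{k-1}(\psi)\ge\rho^*_{k-1}(D)^d-O(1/L)$.*

*Proof.* Replace $M$ by one of the smooth approximations described after Lemma 3.1. Let $s=|\nabla z|$. By Sard's theorem almost every slice is smooth. Its shape operator is $s^{-1}A|_{\nabla z^\perp}$, so it is $(k-1)$-convex. Let $S_j(z)$ be the integral of $\sigma_j$ over the boundary of the slice. For $\chi\ge0$ and $j<k$, the coarea formula gives
$$\int\chi S_j\,dz=\int_{s>0}\chi\,s^{-j-1}T_j(\nabla z,\nabla z).$$

We claim that this is at most $\int\chi\sigma_j+O(1)$. The lemma then follows by taking $j=k-1$ and $\chi=\psi\lambda^{-d}$.

The claim is clear for $j=0$. For $j\ge1$ and $N>1$, let $f$ be the odd function on $[-1,1]$ with $f'(t)=\min\{N,(1-t^2)^{-(j+1)/2}\}$. Then
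$$\operatorname{div}\big(f(\nu_z)T_{j-1}\nabla z\big)=q(\nu_z)\sigma_j-f'(\nu_z)T_j(\nabla z,\nabla z),\qquad q(t)=(1-t^2)f'-jtf .$$
The function $q$ is even and $q(0)=1$. For $t\ge0$ we have $(1-t^2)f''\le(j+1)tf'$, so $q'\le0$. Hence $q\le1$. Also $|f(\nu_z)|\le\frac\pi2s^{-j}$.

Multiply by $\chi$, integrate, and let $N\to\infty$:
$$\int\chi S_j\,dz\le\int\chi\sigma_j+\frac{\pi}{2L}\int|\chi'|S_{j-1}\,dz .$$
The last term is $O(1)$ by induction and (4.4). ∎

### 4.4. Proof of Proposition 4.1

Take $\eta=1/i$. Choose $L=L_i$ so large that, for every fixed $J$ and fixed test functions, the terms $O(1)/L$ and the errors in (P4) tend to zero. From now on $o(1)$ refers to $i\to\infty$.

**Step 1: initial values.** Fix a weight $\psi_1$ supported in $(\frac12,1)$. Over its support and off the contact set, $\sigma_k=c_*\sigma_{k-1}/(Lh)$. This has integral $O(1)$ by (P2) and (4.4). On the contact set, $A\in\Gamma_k$ almost everywhere and (P4) applies. Hence, for every continuous $f(y,\nu)$ that is nonnegative along $\Sigma$,

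$$\frac1{L\binom nk}\int\psi_1\zeta^{k-n}f\,\sigma_k\le\int_\Sigma fH_k^++o(1). \tag{4.9}$$

By (4.7), for every weight $\psi$,

$$\mathcal I_{k-1}(\psi)=\frac1{L\binom nk|\mathbb S^n|}\int\psi\,\lambda^{k-n}\,\frac{x\cdot\nu}{\lambda}\,\sigma_k+o(1). \tag{4.10}$$

Thus $\mathcal I_k(\psi_1)$ and $\mathcal I_{k-1}(\psi_1)$ are bounded. Pass to a subsequence and define
$$r_1^d=\lim\mathcal I_{k-1}(\psi_1),\qquad r_2^{d-1}=\lim\mathcal I_k(\psi_1).$$

Taking $f=1$ in (4.9) gives $r_2\le\rho_k^+(\Omega)$. Taking $f=R-y\cdot\nu$ and using (4.10) gives (4.2). For $\zeta\in(\frac12,1)$ we have $E_\zeta\supset\zeta\Omega$. So Lemma 4.3 gives $r_1\ge\rho^*_{k-1}(\Omega)$, which is positive since $\Omega$ contains a ball.

**Step 2: monotonicity.** Let $\psi$ be a weight supported in $(0,\frac12)$. Apply (4.6) with
$$\chi(\zeta)=\zeta^{-1}\lambda^{j-n}\int_0^\zeta(\psi-\psi_1)\ \ge0 .$$
The equation for $\lambda$ gives
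$$\int(\psi-\psi_1)\lambda^{j-n}\sigma_j=\int\chi\big[(j+1)h\sigma_{j+1}-(n-j)\vartheta\sigma_j\big]+O(1). \tag{4.11}$$

By (P1), $c(|X|)=c_*\vartheta(\zeta)+O(1/L)$. The nonnegative function $hF-c(|X|)$ is supported on the contact set. By (P4), over $\operatorname{supp}\chi$ this set has area at most $CL$, and on it $|A|\le C$ and $hF\le C\eta$. Here $C$ is independent of $\eta$. So replacing $hF$ by $c(|X|)$ below costs only $o(L)$.

For $j=k-1$, the bracket in (4.11) equals $k(hF-c_*\vartheta)\sigma_{k-1}$.

For $j=k$, Lemma 2.1 with $v=\nabla z$ gives
$$h\sigma_{k+1}\le hF\big[N_k\sigma_k+b\,T_{k-1}(A\nabla z,\nabla z)+\nu_z^2\sigma_k\big].$$
After the replacement, the last two terms contribute $O(1)$, by (4.5) and (4.4). The first cancels the other term of the bracket up to $O(1)$, since $(k+1)c_*N_k=n-k$. We conclude that

$$\lim\mathcal I_{k-1}(\psi)=r_1^d,\qquad\limsup\mathcal I_k(\psi)\le r_2^{d-1}. \tag{4.12}$$

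**Step 3: $r_1\le r_2$.** Fix $0<\tau<\frac1{16}$. We claim that
$$\limsup_{i\to\infty}\ \max\{|x|:x\in E_\zeta,\ \tau\le\zeta\le2\tau\}\le\lambda_0r_1+10R_0\tau .$$

Suppose not. By (P3), along a subsequence there are $\zeta_i\to\zeta_*\in[\tau,2\tau]$ and $r'>r_1$ with $E_{\zeta_i}\supset B_{\lambda_0r'}$. Choose $r\in(r_1,r')$. Since $E$ is star-shaped, $E_\zeta\supset B_{\lambda_0r}$ for large $i$ and all $\zeta$ in a fixed interval slightly to the left of $\zeta_*$. Take a weight supported in that interval. Lemma 4.3 and (4.12) give $r_1\ge\rho^*_{k-1}(B_r)\ge r$, a contradiction.

Now take a weight supported in $(\tau,2\tau)$. By the claim, (4.10) and (4.12),
$$r_1^d\le(r_1+10R_0\tau/\lambda_0)\,r_2^{d-1}.$$
Letting $\tau\to0$ gives $r_1\le r_2$.

**Step 4: the case $D^2\phi\in\Gamma_{k+1}$.** We show that, for fixed $\eta$ and large $L$, $E$ and $\mathcal O$ coincide in $\{\zeta>\frac12\}$. If the $L_i$ are chosen large enough, (P4) then gives $r_1=\rho_{k-1}(\Omega)$.

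Choose a smooth $\omega>0$ with $\omega'>0$ and $\omega(t)\le\min\{e^{t/\eta},3\}$, such that $\omega(t)=e^{t/\eta}$ whenever $e^{t/\eta}\le2$. Put $w=\omega\circ\phi$. Then $\zeta w(y)\le1$ on $\mathcal O\cap\{z>0\}$. It suffices to prove the same bound on $E\cap\{z>0\}$.

If it fails, $\zeta w$ attains its maximum at a point of $M$ outside the contact set. At this point $\zeta>\frac13$, so $|y|=O(1)$ and $hF=c_*/L$. A level set of $zw$ touches $M$ there from outside.

In (4.3) we have $|QD\phi|=O(1/L)$, so $QD^2w\,Q=\omega'\,QD^2\phi\,Q+O(L^{-2})$. By (2.1), the matrices $QD^2\phi\,Q$ lie in a compact subset of $\Gamma_k$ independent of $L$. The factor $L^2/(1+|p|^2)$ is bounded below. So on the level set $hF$ is bounded below by a positive constant independent of $L$. For large $L$ this contradicts $hF=c_*/L$. ∎

### 4.5. Conclusion

*Proof of Theorem 1.* The isoperimetric inequality gives $\rho_{-1}\le\rho_0^*$. Suppose that $\rho_{-1}\le\rho_0^*\le\dots\le\rho^*_{k-1}$ for all domains. Then the hypothesis of Proposition 4.1 holds, so $\rho^*_{k-1}\le\rho_k^+$ for all domains. For a $k$-convex $D\supset\Omega$ this gives
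$$\rho^*_{k-1}(\Omega)\le\rho^*_{k-1}(D)\le\rho_k(D).$$
Thus $\rho^*_{k-1}\le\rho_k^*$, and the induction continues.

Suppose $\rho_{-1}(\Omega)=\rho_k^+(\Omega)$. Then there are domains $D_i\supset\Omega$ with $\rho_0(D_i)\to\rho_{-1}(\Omega)$. The isoperimetric inequality forces $|D_i\setminus\Omega|\to0$. Lower semicontinuity of perimeter gives $\rho_0(\Omega)\le\rho_{-1}(\Omega)$, so $\Omega$ is a ball. ∎

*Proof of Theorem 2.* Both hypotheses persist when $k$ is decreased, so it suffices to prove $\rho_{k-1}\le\rho_k$.

(a) Replacing $\phi$ by $\phi+\varepsilon|y|^2$ and letting $\varepsilon\to0$ at the end, we may assume $D^2\phi\in\Gamma_{k+1}$. Then $\Omega$ is $k$-convex.

Choose $\phi_1\in C^\infty(\mathbb R^m)$ with positive definite Hessian and linear growth, negative on the convex hull of $\overline\Omega$ and positive outside a compact subset of $U$. For large $N$, a regularized maximum of $\phi$ and $N\phi_1$ agrees with $\phi$ near $\overline\Omega$ and can be continued by $N\phi_1$ to all of $\mathbb R^m$. A second regularized maximum, with a suitable $\alpha\sqrt{1+|y|^2}-\alpha'$, gives a defining function. Regularized maxima preserve the condition $D^2\phi\in\Gamma_{k+1}$. Proposition 4.1 now gives $\rho_{k-1}=r_1\le\rho_k$.

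(b) Let the ball be $B_R(0)$. Then $r_2\ge\rho_{-1}\ge e^{-1/(n+1)}R\ge(1-1/d)R$. By Minkowski's formula $\int_\Sigma(y\cdot\nu)H_k=\int_\Sigma H_{k-1}$, the right side of (4.2) equals $R\rho_k^{d-1}-\rho_{k-1}^d$. Using $r_1\le r_2\le\rho_k$, we get
$$\rho_{k-1}^d\le r_2^d+\tfrac d{d-1}\,r_2\big(\rho_k^{d-1}-r_2^{d-1}\big)\le\rho_k^d .$$
The last step is the convexity of $t\mapsto t^{d/(d-1)}$. ∎

Part (b) is in the spirit of the comparisons with the outward-minimizing hull used for $n=2$ in [M1, M2].

## 5. Proof of Theorem 3

This section is independent of §§3–4 and reuses some letters. Let $\Omega$ be $(k+1)$-convex, scaled so that $|\Sigma|=|\mathbb S^n|$. We must show that $\int_\Sigma\sigma_k(A)\ge\binom nk|\mathbb S^n|$.

### 5.1. An identity

Let $v\in C^\infty(\Sigma)$ satisfy $s=|\nabla v|<1$. Put $e=\nabla v/s$, choosing any unit tangent vector if $s=0$. A prime denotes restriction to $e^\perp\subset T_x\Sigma$. Note that $A'\in\overline\Gamma_k$. For $0\le t\le1$ set
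$$w_t=\sqrt{1-t^2s^2},\qquad B_t=t\nabla^2v+w_tA,\qquad w=w_1,\qquad B=B_1,$$
and define
$$\mathcal T[v]=w\,\sigma_k(B')+\frac{\sigma_k(B)-\sigma_k(B')}{w}+(k+1)\int_0^1\frac{ts^2}{w_t}\,\sigma_k(B_t')\,dt .$$
This is a continuous function of $(\nabla v,\nabla^2v)$, also at $s=0$.

**Lemma 5.1.** $\int_\Sigma\mathcal T[v]=\int_\Sigma\sigma_k(A)$.

*Proof.* Let $\xi_t=t\nabla v+w_t\nu$. This is a unit vector field, and the tangential part of $d\xi_t$ is $B_t$. Let $V(t,\tau)$ be the algebraic volume enclosed by the map $Y=x+\tau\xi_t$. Its first variation is $\int_\Sigma\det(\partial Y,dY)$.

Let $\hat e=w_te-ts\nu$, so that $\partial_t\xi_t=(s/w_t)\hat e$ and $e=ts\,\xi_t+w_t\hat e$. Computing in an orthonormal frame $(\xi_t,\hat e,e_2,\dots,e_n)$ gives
$$\partial_\tau V=\int_\Sigma w_t\det\big(\mathrm{Id}+\tau\operatorname{diag}(w_t^{-2},1,\dots,1)B_t\big),\qquad\partial_tV=-\tau\int_\Sigma\frac{ts^2}{w_t}\det(\mathrm{Id}+\tau B_t').$$
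Compare the coefficients of $\tau^k$ in $\partial_t\partial_\tau V=\partial_\tau\partial_tV$, use (2.1), and integrate over $t\in[0,1]$. ∎

Put
$$\Lambda(s)=w+(k+1)\int_0^1\frac{t^{k+1}s^2}{w_t}\,dt .$$
We have $\int_0^1ts^2w_t^{-1}dt=1-w$, and this integrand is increasing in $t$. By Chebyshev's integral inequality, $\Lambda(s)\ge1$ on $[0,1]$, with equality only at $s=0$.

**Lemma 5.2.** *If $B=P+\mu A$ with $P\ge0$ and $0\le\mu\le2w$, then*
$$\mathcal T[v]\ge\Lambda(s)\,\sigma_k(P')+\frac{\sigma_k(P)-\sigma_k(P')}{w}\ \ge0 .$$

*Proof.* Write $\sigma_k(P+\mu A)=\sum M_i\mu^i$ and $\sigma_k(P'+\mu A')=\sum M_i'\mu^i$. All coefficients are nonnegative. We have $B_t=tP+(w_t-tw+t\mu)A$, and
$$w_t-tw+t\mu\ge\mu\,\frac{w_t+tw}{2w}.$$

The terms with $i=0$ give the asserted bound. For $i\ge1$, the terms of index $i$ sum to at least
$$\frac{\mu^i}{w}\big[M_i-s^2(1-\gamma_i)M_i'\big],\qquad\gamma_i=(k+1)\int_0^1t^{k-i+1}\frac w{w_t}\Big(\frac{w_t+tw}{2w}\Big)^i dt .$$
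Since $(w_t+tw)^2\ge4tww_t$ and $w_t+tw\ge2tw$, we have $\gamma_i\ge1$ for $i\ge2$. Also $\gamma_1\ge\frac12$. It remains to show that $M_1'\le2M_1$.

With the eigenvectors of $P$ fixed, both sides are homogeneous of degree $k-1$ in the eigenvalues of $P$ and affine in each one. So we may assume that $P$ is an orthogonal projection of rank $k-1$, with kernel $W$. Then
$$M_1=\operatorname{tr}A|_W,\qquad M_1'=\sigma_{k-1}(P')\operatorname{tr}A|_{W\cap e^\perp},\qquad0\le\sigma_{k-1}(P')\le1 .$$
Since $A|_W\in\overline\Gamma_2$, the norm of $A|_W$ is at most its trace. Hence $\operatorname{tr}A|_{W\cap e^\perp}\le2\operatorname{tr}A|_W$. ∎

### 5.2. The transport potential

By Kantorovich duality [V], there are functions
$$u(x)=\max_{\xi\in\mathbb S^n}\big(x\cdot\xi-\psi(\xi)\big),\qquad\psi(\xi)=\max_{x\in\Sigma}\big(x\cdot\xi-u(x)\big)$$
and a coupling $\pi$ of the area measures of $\Sigma$ and $\mathbb S^n$ that is concentrated on
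$$Z=\{(x,\xi)\in\Sigma\times\mathbb S^n:u(x)+\psi(\xi)=x\cdot\xi\}.$$

The function $u$ is $1$-Lipschitz for the Euclidean distance and semiconvex on $\Sigma$. By Alexandrov's theorem it is twice differentiable on a set $G\subset\Sigma$ of full measure. From now on $s,w,e$ refer to $u$.

If $(x,\xi)\in Z$ and $x\in G$, then $u-\langle\xi,\cdot\rangle$ has a minimum at $x$. Thus
$$\xi=\nabla u\pm w\nu,\qquad P=P_{x,\xi}:=\nabla^2u+(\xi\cdot\nu)A\ge0 .$$
Define
$$\mathcal D(x,\xi)=\sigma_k(P')+\begin{cases}\big(\sigma_k(P)-\sigma_k(P')\big)/w,&w>0,\\ \max\{A(e,e),0\}\,\sigma_{k-1}(P'),&w=0.\end{cases}$$

**Lemma 5.3.** *There is a function $\mathcal T_*$ on $G$ with $\int_\Sigma\mathcal T_*\le\int_\Sigma\sigma_k(A)$ and*
$$\mathcal T_*(x)\ge\mathcal D(x,\xi)+(\Lambda(s)-1)\,\sigma_k(P')$$
*for all $(x,\xi)\in Z$ with $x\in G$.*

*Proof.* Let $\Pi$ be the nearest point projection onto $\Sigma$ and let $\varrho$ be a mollifier. Put $u_\varepsilon(x)=\int u(\Pi(x+\varepsilon y))\varrho(y)\,dy$. The first two derivatives of $u_\varepsilon$ converge to those of $u$ at every point of $G$.

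At every point, $u$ is touched from below by an affine function with unit gradient. Averaging, we see that $u_\varepsilon$ is touched from below at every point by a smooth function that is within $C\varepsilon$, in $C^2(\Sigma)$, of an affine function with gradient of length at most $1$.

Fix $0<\theta<1$ and put $v=\theta u_\varepsilon+C'\varepsilon|x|^2$, with $C'$ large. For small $\varepsilon$, at each point there is a number $a$ with $\nabla^2v+aA\ge0$ and $|\nabla v|^2+a^2<1$. So Lemma 5.2 gives $\mathcal T[v]\ge0$. By Lemma 5.1 and Fatou's lemma, $\mathcal T[\theta u]\ge0$ and $\int\mathcal T[\theta u]\le\int\sigma_k(A)$.

Let $\mathcal T_*=\liminf_{\theta\to1}\mathcal T[\theta u]$. The integral bound follows from Fatou's lemma again. Where $w>0$, the pointwise bound is Lemma 5.2 with $\mu\in\{0,2w\}$.

Where $w=0$, we have $P=\nabla^2u$. The Lipschitz bound along the geodesic in direction $e$ gives $P(e,e)\le0$, and hence $Pe=0$. For $\theta u$ we have $B=\theta P+\sqrt{1-\theta^2}\,A$. Lemma 5.2 gives $\mathcal T_*\ge\Lambda(1)\sigma_k(P')$. On the other hand, the middle term of $\mathcal T[\theta u]$ tends to $A(e,e)\sigma_{k-1}(P')$, and the other two terms sum to at least $\Lambda(\theta)\theta^k\sigma_k(P')$. These two estimates together give the bound. ∎

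### 5.3. The last point of a ray

At almost every $\xi$ the function $\psi$ is differentiable, and then the fibre $Z_\xi\subset\Sigma$ lies on a line parallel to $\xi$. Let $x^*(\xi)$ be the last point of the fibre in the direction $\xi$. Call $\xi$ *single* if $Z_\xi$ is one point, and *multiple* otherwise.

If $x\in Z_\xi$, $t>0$ and $x+t\xi\in\Sigma$, then $x+t\xi\in Z_\xi$, because $u$ is $1$-Lipschitz. So the ray beyond $x^*$ lies outside $\overline\Omega$. Hence $\xi\cdot\nu\ge0$ at $x^*$, and $A(\xi,\xi)\ge0$ there if $\xi\cdot\nu=0$.

Suppose $\xi$ is multiple, say $x=x^*-t\xi\in Z_\xi$ with $t>0$. For $(y,\xi')\in Z$ we have $(\xi'-\xi)\cdot(y-x)\ge0$. Since $(\xi'-\xi)\cdot\xi=-\frac12|\xi'-\xi|^2$, this gives

$$|\xi'-\xi|\le\frac4t\,|(y-x^*)^\perp|\qquad\text{if }|y-x^*|\le t/2, \tag{5.1}$$

where $\perp$ is the projection onto $\xi^\perp$. So $x^*$ is paired with no other direction. Moreover, the map $x^*\mapsto\xi$ is pointwise Lipschitz at such points, and thus sends null sets of them to null sets.

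The single directions with $x^*\notin G$ have measure at most $\pi((\Sigma\setminus G)\times\mathbb S^n)=0$. Therefore $x^*(\xi)\in G$ for almost every $\xi$.

Let $G^*\subset G$ be the set of these last points. The map $\xi(x)=\nabla u+w\nu$ is a bijection from $G^*$ onto a set of full measure in $\mathbb S^n$. It is differentiable relative to each of the subsets $\{w>0\}$ and $\{w=0\}$, with Jacobian

$$\mathcal J=\frac{\det P}{w}\quad(w>0),\qquad\mathcal J=A(e,e)\det P'\quad(w=0).$$

Indeed, in the first case $P$ is the tangential part of $d\xi$, and in the second $d\xi(a)=Pa-A(a,e)\nu$. The area formula gives

$$\int_{G^*}f(\xi(x))\,\mathcal J=\int_{\mathbb S^n}f\qquad(f\ge0). \tag{5.2}$$

By (5.1), $d\xi(e)=0$ almost everywhere on the part of $G^*$ where $w=0$ and $\xi$ is multiple. Discard a null set of directions, together with their last points. We may then assume that $\mathcal J>0$ on $G^*$, and that $w>0$ at $x^*(\xi)$ for all multiple $\xi$.

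**Lemma 5.4.** *There is a measurable function $\ell>0$ on $\mathbb S^n$ such that, for almost every $\xi$,*
$$\sigma_k(P'_{x,\xi})\ge\tbinom{n-1}k\ell^{-k}\qquad\text{for all }x\in Z_\xi\cap G, \tag{5.3}$$
$$\mathcal D(x^*,\xi)\ge\tbinom{n-1}k\ell^{-k}+\tbinom{n-1}{k-1}\mathcal J\,\ell^{\,n-k}. \tag{5.4}$$
*If $\xi$ is single, the first term on the right of (5.4) can be replaced by $\sigma_k(P'_{x^*,\xi})$.*

*Proof.* Suppose first that $\xi$ is single. Define $\ell$ by $\ell^{1-n}=\det P'$. Then (5.3) is Maclaurin's inequality. The matrix $P-\frac{\det P}{\det P'}\,e\otimes e$ is nonnegative and restricts to $P'$. Therefore
$$\sigma_k(P)-\sigma_k(P')\ge\frac{\det P}{\det P'}\,\sigma_{k-1}(P').$$
For both $w>0$ and $w=0$ it follows that $\mathcal D\ge\sigma_k(P')+\mathcal J\,\sigma_{k-1}(P')/\det P'$. Maclaurin's inequality finishes this case.

Suppose now that $\xi$ is multiple. Projection along $\xi$ identifies $T_{x^*}\Sigma$ with $\xi^\perp$. It carries $P_{x^*,\xi}$ to a form $\beta$ with eigenvalues $\beta_1\ge\dots\ge\beta_n>0$, and $\mathcal J=w\det\beta$. Define $\ell$ by $\ell^{1-n}=\beta_2\cdots\beta_n$.

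Let $x\in Z_\xi\cap G$. For $y\in\Sigma$ near $x$, let $y^*$ be the point of $\Sigma$ near $x^*$ on the ray $y+[0,\infty)\xi$. The Lipschitz bound gives
$$u(y^*)-\xi\cdot y^*\le u(y)-\xi\cdot y,$$
with equality at $y=x$. So $P'_{x,\xi}$ dominates the restriction of $\beta$ to a hyperplane of $\xi^\perp$. By interlacing, $\sigma_k(P'_{x,\xi})\ge\sigma_k(\beta_2,\dots,\beta_n)$, and (5.3) follows from Maclaurin's inequality.

At $x^*$, formula (2.1) gives
$$\mathcal D=w\,\sigma_k(\beta)+(1-w)\sigma_k(P')\ge\sigma_k(\beta_2,\dots,\beta_n)+w\beta_1\,\sigma_{k-1}(\beta_2,\dots,\beta_n).$$
Since $w\beta_1=\mathcal J\ell^{\,n-1}$, Maclaurin's inequality gives (5.4). ∎

### 5.4. End of the proof

We claim that for $\pi$-almost every $(x,\xi)$,

$$\mathcal T_*(x)\ge\tbinom{n-1}k\ell(\xi)^{-k}+\mathbf 1_{G^*}(x)\tbinom{n-1}{k-1}\mathcal J(x)\,\ell(\xi(x))^{n-k}. \tag{5.5}$$

We use Lemma 5.3 in each of three cases.

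- If $x\notin G^*$, then (5.5) follows from (5.3).
- If $x\in G^*$ and $\xi=\xi(x)$, it follows from (5.4).
- If $x\in G^*$ and $\xi\ne\xi(x)$, then $\xi(x)$ is single by (5.1), and $P_{x,\xi(x)}=P_{x,\xi}+2wA$. Since $A'\in\overline\Gamma_k$, we have $\sigma_k(P'_{x,\xi(x)})\ge\sigma_k(P'_{x,\xi})$. Now apply the last sentence of Lemma 5.4 to $\xi(x)$, and (5.3) to $\xi$.

Integrate (5.5) against $\pi$ and use (5.2):
$$\int_\Sigma\sigma_k(A)\ge\binom nk\int_{\mathbb S^n}\Big(\frac{n-k}n\,\ell^{-k}+\frac kn\,\ell^{\,n-k}\Big)\ge\binom nk|\mathbb S^n| .$$
The last step is the arithmetic–geometric mean inequality. This proves $\rho_0\le\rho_k$.

Suppose equality holds. By Lemma 5.3 and (5.3), inequality (5.5) is strict wherever $\nabla u\ne0$. So $u$ is locally constant, and $P=\pm A$ is nonnegative and nonzero almost everywhere. Since $\operatorname{tr}A\ge0$, it follows that $A\ge0$. Thus $\Omega$ is a disjoint union of convex bodies. Apply the classical Alexandrov–Fenchel inequality, with its equality case, to each of them. Because $t\mapsto t^{(n-k)/n}$ is strictly subadditive, there is only one component, and it is a ball. ∎
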